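\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OR}{\Theta_{\vee}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\title{Density of Shannon capacities\\via locally bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Shannon capacity $\Theta(G)$ of a graph, introduced in 1956, is either equal to $1$ or at least $2$. Its set of values is known to have accumulation points, in contrast to the value sets of its tensor analogues over finite fields. To our knowledge, however, this set was not known to be dense in any interval. We determine its closure: it is $\{1\}\cup[2,\infty)$. More precisely, for all integers $2\le a\le k$, the capacities of graphs with independence number $a$ and clique cover number $k$ are dense in $[a,k]$. We extend the density statement to a general class of graph parameters, which includes the entanglement-assisted capacity. We also show that any two non-complete graphs are joined by a sequence of arbitrarily short steps in the asymptotic spectrum distance of de Boer, Buys and Zuiddam.

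The proof has two parts. First, if the complement of a graph has no short odd cycles, then deleting a vertex hardly changes its capacity, as long as the graph remains non-complete. Second, short odd cycles in the complement can always be removed at an arbitrarily small cost in capacity. For the second part we give a lossless version of the construction by which Steiner, building on work of OpenAI, proved that multicolor Ramsey numbers of odd cycles are superexponential.
\end{abstract}

\section{Introduction}

In 1956, Shannon~\cite{Shannon} asked how much information can be sent through a noisy channel if no errors at all are tolerated. If the edges of a graph $G$ record which input letters can be confused, then the answer is the logarithm of the \emph{Shannon capacity}
\[
 \Theta(G):=\sup_{n\ge1}\alpha(G^{\boxtimes n})^{1/n}=\lim_{n\to\infty}\alpha(G^{\boxtimes n})^{1/n},
\]
where $\alpha$ is the independence number and $\boxtimes$ the strong product. Shannon observed that
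\begin{equation}\label{eq:shannon}
 \alpha(G)\le\Theta(G)\le\overline{\chi}(G),
\end{equation}
where $\overline{\chi}(G):=\chi(\overline G)$ is the clique cover number. Attempts to compute $\Theta$ have led to the theta function of Lov\'asz~\cite{Lovasz79}, the rank bound of Haemers~\cite{Haemers} and the duality theorem of Zuiddam~\cite{Zuiddam}. They have also revealed rather erratic behavior~\cite{AlonUnion,AlonLubetzky}, and the capacity of the $7$-cycle is still unknown.

Since individual values are so hard to determine, it is natural to study the set of all values,
\[
 \cS:=\{\Theta(G): G\text{ a finite graph}\}.
\]
For asymptotic parameters of tensors, the problem of finding the gaps and accumulation points of the value set has attracted much recent work; see Bri\"et, Christandl, Leigh, Shpilka and Zuiddam~\cite{BCLSZ} and the references there. These authors prove that over any finite field the asymptotic subrank of $3$-tensors, which is the tensor analogue of $\Theta$, has no accumulation points. For graphs there is one obvious gap: complete graphs have capacity $1$, and all other graphs have capacity at least $2$. The graph version of the problem asks whether there are any others.

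\begin{que}\label{que:dense}
Is $\cS$ dense in $[2,\infty)$?
\end{que}

As pointed out in~\cite{CHNVZ}, the set $\cS$ is not discrete. Bohman and Holzman~\cite{BohmanHolzman} proved that complements of odd cycles have capacity greater than $2$, which makes $2$ a limit of capacities from above. The strongest results concern the \emph{fraction graphs} $E_{p/q}$ with $p/q\ge2$, in which two elements of $\mathbb{Z}_p$ are adjacent if their cyclic distance is less than $q$. Schrijver and Polak~\cite[Chapter~9]{Polak} used them to show that every integer $k\ge3$ is a limit of capacities from below. De Boer, Buys and Zuiddam~\cite{dBBZ} proved that the monotone function $p/q\mapsto\Theta(E_{p/q})$ is right-continuous and has no jumps at irrational numbers. Left-continuity at all rational numbers would therefore answer Question~\ref{que:dense}, but convergence from the left is posed as an open problem in~\cite{dBBZ}. We are not aware of any interval in which $\cS$ was known to be dense.

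Our first main result answers Question~\ref{que:dense} by a different route, which does not use fraction graphs. It shows that, up to an arbitrarily small error, \eqref{eq:shannon} is the only relation between the three parameters on non-complete graphs.

\begin{thm}\label{thm:main}
Let $a,k$ be integers and $r$ a real number with $2\le a\le r\le k$. For every $\eps>0$ there is a graph $G$ with
\[
 \alpha(G)=a,\qquad \overline{\chi}(G)=k,\qquad |\Theta(G)-r|<\eps.
\]
In particular, the closure of $\cS$ is $\{1\}\cup[2,\infty)$.
\end{thm}

The definition of $\Theta$ also makes sense for infinite graphs, and there no error is needed.

\begin{cor}\label{cor:infinite}
Every real number $r\ge2$ is the Shannon capacity of a countable graph with independence number $2$.
\end{cor}

From now on it is convenient to pass to complements. We write $\OR(G):=\Theta(\overline G)$ and call this the \emph{OR-capacity} of $G$. Our argument uses only four simple properties of $\OR$, and we call any graph parameter with these properties \emph{capacity-like}; see Definition~\ref{def:like}. Recall that the \emph{odd-girth} of a graph is the minimum length of an odd cycle in it, or $\infty$ if the graph is bipartite.

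\begin{thm}\label{thm:meta}
The following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
 \item For every capacity-like parameter $f$, every real $r\ge2$, every odd $g\ge5$ and every $\eps>0$, there is a graph $G$ of odd-girth at least $g$ with $r-\eps<f(G)\le r$.
 \item Let $G$ and $H$ be graphs with at least one edge each, and let $\eps>0$. Then there is a sequence of graphs $G=G_0,G_1,\ldots,G_t=H$ such that $|f(G_i)-f(G_{i-1})|<\eps$ for all $1\le i\le t$ and all capacity-like parameters $f$ simultaneously.
\end{enumerate}
\end{thm}

The next statement lists some parameters to which this applies.

\begin{thm}\label{thm:examples}
The parameter $G\mapsto F(\overline G)$ is capacity-like whenever $F$ is one of the following:
\begin{itemize}
 \item the Shannon capacity;
 \item a point of the asymptotic spectrum of graphs $\cX$~\cite{Zuiddam}, such as the Lov\'asz theta function or a fractional Haemers bound~\cite{BukhCox};
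 \item the entanglement-assisted or the quantum Shannon capacity (see~\cite{LiZuiddam}).
\end{itemize}
\end{thm}

The second item has a geometric consequence. De Boer, Buys and Zuiddam~\cite{dBBZ} developed a theory of graph limits based on the \emph{asymptotic spectrum distance}
\[
 d(G,H):=\sup_{F\in\cX}|F(G)-F(H)|,
\]
and constructed non-trivial sequences converging to every fraction graph. By Theorem~\ref{thm:meta}(b), any two non-complete graphs are joined by a finite sequence of arbitrarily short steps in this distance. In particular, no non-complete graph $G$ is an isolated point: walk from $G$ towards a large edgeless graph, and stop at the first graph whose distance from $G$ is positive.

The idea of the proof is a discrete intermediate value argument. We start with a graph of large OR-capacity and delete its vertices one at a time. In general the capacity may fall by $1$ in each step, as it does for complete graphs. We show that in a graph of large odd-girth all steps are tiny. We therefore need graphs that have large odd-girth and large OR-capacity at the same time, and these are supplied by Ramsey theory.

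\begin{thm}\label{thm:lossless}
For every graph $F$, every odd $g\ge3$ and every $\eps>0$, there is a graph $Z$ of odd-girth at least $g$ that has a homomorphism to $F$ and satisfies $\OR(Z)>\OR(F)-\eps$.
\end{thm}

Since $Z$ maps to $F$, we also have $\OR(Z)\le\OR(F)$. Thus Theorem~\ref{thm:lossless} is an odd-girth analogue, for capacity, of the sparse incomparability lemma of Ne\v{s}et\v{r}il and R\"odl~\cite{NesetrilRodl}.

Let us explain where this theorem comes from. If the edges of $K_N$ are colored with $q$ colors, then the disjoint union of the color classes has OR-capacity at least $N^{1/q}$. This link between capacity and Ramsey numbers goes back to Erd\H{o}s, McEliece and Taylor~\cite{EMT}; see also Alon and Orlitsky~\cite{AlonOrlitsky}. In 2026, OpenAI~\cite{OpenAI} proved that the multicolor Ramsey number of the triangle is superexponential, so that triangle-free graphs have unbounded OR-capacity. Steiner~\cite{Steiner} found that refining their coloring by a second coordinate raises the odd-girth of all color classes by $2$. He deduced superexponential bounds for any fixed odd-girth, and used them to find locally bipartite subgraphs of large chromatic number.

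Steiner's bound, together with our deletion lemma (Lemma~\ref{lem:deletion}), is already enough to answer Question~\ref{que:dense}. For Theorem~\ref{thm:main} in full and for Theorem~\ref{thm:meta}(b), we use $k$-colorable graphs whose OR-capacity is close to $k$. The recursion in~\cite{Steiner} is designed to use few colors and gives up a constant factor in the growth rate. We show that this loss disappears when the number of colors is allowed to be large.

\paragraph*{Organization.} In Section~\ref{sec:meta} we define capacity-like parameters, prove the deletion lemma, and derive Theorems~\ref{thm:meta} and~\ref{thm:main} from Theorems~\ref{thm:lossless} and~\ref{thm:examples}. The latter two are proved in Sections~\ref{sec:ramsey} and~\ref{sec:examples}, respectively. Section~\ref{sec:conc} contains some open problems, and Appendix~\ref{app} contains the proof of Corollary~\ref{cor:infinite}.

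\paragraph*{Notation and Terminology.} Graphs are simple, and finite unless stated otherwise. Graph parameters are only evaluated on graphs with at least one vertex. We write $[n]=\{1,\ldots,n\}$, and $\omega$, $\chi$, $\chi_f$ for the clique number, the chromatic number and the fractional chromatic number. The disjoint union of two graphs is $G\sqcup H$, and $G\to H$ means that there is a homomorphism from $G$ to $H$. A closed walk of odd length contains an odd cycle. Hence, if $G\to H$, then the odd-girth of $G$ is at least that of $H$.

The \emph{OR-product} $G\vee H$ has vertex-set $V(G)\times V(H)$, with $(u,v)$ adjacent to $(u',v')$ if $uu'\in E(G)$ or $vv'\in E(H)$. We write $G^n$ for the $n$-fold OR-product of $G$ with itself. It is the complement of $\overline G^{\boxtimes n}$, and so
\[
 \OR(G)=\sup_{n\ge1}\omega(G^n)^{1/n}=\lim_{n\to\infty}\omega(G^n)^{1/n}.
\]

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:meta}}\label{sec:meta}

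We begin with the class of parameters under consideration.

\begin{defi}\label{def:like}
A real-valued graph parameter $f$ is \emph{capacity-like} if the following hold for all graphs $G,H$ and all positive integers $k,n$.
\begin{enumerate}[label=\textup{(C\arabic*)}]
 \item $f(K_k)=k$.
 \item If $G\to H$, then $f(G)\le f(H)$.
 \item $f(G^n)=f(G)^n$.
 \item $f(K_k\vee G)\le k\,f(G)$.
\end{enumerate}
\end{defi}

Since $K_{\omega(G^n)}\to G^n$ and $G\to K_{\chi(G)}$, conditions (C1)--(C3) imply
\begin{equation}\label{eq:sandwich}
 \OR(G)\le f(G)\le\chi(G).
\end{equation}

The following deletion lemma is the reason why odd-girth matters for Question~\ref{que:dense}. Its proof combines two known devices. One is to cut a graph along a distance layer chosen from many, as in Baker's shifting technique~\cite{Baker}; cuts of this kind were applied to monochromatic odd cycles by Gir\~ao and Hunter~\cite{GiraoHunter}. The other is to cover a large power by a few random subsets. This is used in~\cite{Vrana,dBBZ} to compare a vertex-transitive graph with its induced subgraphs, whereas here no symmetry is available. For $m\ge2$ we set
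\[
 \lambda_m:=(em/2)^{2/m},
\]
and note that $\lambda_m\to1$ as $m\to\infty$.

\begin{lem}\label{lem:deletion}
Let $m\ge2$, let $G$ be a graph with at least one edge, let $Z$ be a graph of odd-girth at least $2m+3$, and let $v\in V(Z)$. Then every capacity-like parameter $f$ satisfies
\[
 f(G\sqcup Z)\le\lambda_m\cdot f\bigl(G\sqcup(Z-v)\bigr).
\]
\end{lem}

\begin{proof}
Write $H:=G\sqcup Z$, $H':=H-v$ and $V:=V(H)$, and fix an edge $p_0p_1$ of $G$. For $0\le i\le m$, let $L_i$ be the (possibly empty) set of vertices at distance exactly $i$ from $v$. An edge inside $L_i$ would give a closed walk of length $2i+1\le2m+1$ in $Z$. Hence each $L_i$ is independent.

For $i\in[m]$, let $B_i:=L_0\cup\cdots\cup L_{i-1}$. Define $h_i:V\to V(H')$ by sending a vertex of $L_j$ with $j\le i$ to $p_0$ if $j$ is even and to $p_1$ if $j$ is odd, and by fixing all other vertices. Every edge of $H-L_i$ either lies inside $B_i$, where it joins two consecutive layers, or has both ends outside $B_i\cup L_i$. Therefore $h_i$ restricts to a homomorphism $H-L_i\to H'$.

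Let $n$ be a positive multiple of $m$. For $\xi\in[m]^n$ and $x\in V^n$, put
\[
 S_\xi(x):=\{c\in[n]: x_c\in L_{\xi_c}\},
\]
and call $\xi$ \emph{good} for $x$ if $|S_\xi(x)|\le2n/m$. Fix $x$ and choose $\xi$ uniformly at random. As the layers are disjoint, the expected size of $S_\xi(x)$ is at most $n/m$. By Markov's inequality, $\xi$ is good for $x$ with probability at least $1/2$. If we choose $n|V|$ such vectors independently, then the probability that some $x$ has no good vector among them is at most $|V|^n2^{-n|V|}<1$. So there is a set $\Xi\subseteq[m]^n$ with $|\Xi|\le n|V|$ that contains a good vector $\xi(x)$ for every $x\in V^n$.

Partition $V^n$ into classes according to the pair $\bigl(\xi(x),S_{\xi(x)}(x)\bigr)$. By the standard estimate $\sum_{i\le u}\binom ni\le(en/u)^u$ for $1\le u\le n$, the number $M$ of classes satisfies
\[
 M\le n|V|\sum_{i\le2n/m}\binom ni\le n|V|\,\lambda_m^n.
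\]
We claim that on the class belonging to a pair $(\xi,S)$, the map $x\mapsto(h_{\xi_c}(x_c))_{c\in[n]}$ is a homomorphism into $(H')^n$. Indeed, let $x,y$ be in this class and adjacent in $H^n$, say $x_cy_c\in E(H)$. If $c\in S$, then both $x_c$ and $y_c$ lie in the independent set $L_{\xi_c}$, which is impossible. So $c\notin S$, and neither of them lies in $L_{\xi_c}$. Hence $h_{\xi_c}$ maps $x_cy_c$ to an edge of $H'$, which proves the claim.

Recording the class of $x$ in an extra coordinate, we obtain $H^n\to K_M\vee(H')^n$. By (C2)--(C4),
\[
 f(H)^n=f(H^n)\le M\,f(H')^n\le n|V|\,\lambda_m^n\,f(H')^n.
\]
Taking $n$-th roots and letting $n\to\infty$ proves the lemma.
\end{proof}

Combining this with Theorem~\ref{thm:lossless}, we can climb from any graph with an edge to a complete graph in small steps.

\begin{lem}\label{lem:ladder}
Let $G$ be a graph with at least one edge, let $k\ge\chi(G)$ be an integer, let $g\ge5$ be odd and let $\eps>0$. Then there are $k$-colorable graphs $Z_1,\ldots,Z_t$ of odd-girth at least $g$ such that the graphs $G_0:=G$ and $G_i:=G\sqcup Z_i$ have the following properties for every capacity-like parameter $f$.
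\begin{enumerate}[label=\textup{(\roman*)}]
 \item $0\le f(G_i)-f(G_{i-1})<\eps$ for all $i\in[t]$.
 \item $k-\eps<f(G_t)\le k$.
 \item For every real $r$ with $f(G)\le r\le k$, there is an index $0\le i\le t$ with $r-\eps<f(G_i)\le r$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof, assuming Theorem~\ref{thm:lossless}]
Choose $m\ge2$ with $2m+3\ge g$ and $(\lambda_m-1)k<\eps$. Theorem~\ref{thm:lossless} with $F=K_k$ gives a $k$-colorable graph $Z$ of odd-girth at least $2m+3$ with $\OR(Z)>k-\eps$. List its vertices as $v_1,\ldots,v_t$, and let $Z_i$ be the subgraph induced by $v_1,\ldots,v_i$.

Each $G_i$ is $k$-colorable, so $f(G_i)\le k$ by~\eqref{eq:sandwich}. By (C2) and Lemma~\ref{lem:deletion},
\[
 0\le f(G_i)-f(G_{i-1})\le(\lambda_m-1)f(G_{i-1})\le(\lambda_m-1)k<\eps,
\]
which is (i). Next, $f(G_t)\ge f(Z)\ge\OR(Z)>k-\eps$, which gives (ii). For (iii), take the largest $i$ with $f(G_i)\le r$. If $i=t$, then $f(G_i)>k-\eps\ge r-\eps$ by (ii). Otherwise $f(G_{i+1})>r$, and so $f(G_i)>r-\eps$ by (i).
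\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
Part (a) is Lemma~\ref{lem:ladder}(iii) with $G=K_2$ and $k=\lceil r\rceil$.

For (b), let $k:=\max\{\chi(G),\chi(H)\}$ and apply Lemma~\ref{lem:ladder} to $G$ with $g=5$. By (i), (ii) and (C1), every capacity-like parameter changes by less than $\eps$ in each step of the sequence $G_0,\ldots,G_t,K_k$. In the same way we obtain a sequence from $H$ to $K_k$. The first sequence followed by the reverse of the second is as required.
\end{proof}

To prescribe the chromatic number exactly, we use three classical facts. The Kneser graph of $u$-element subsets of $[2u+k-2]$ has chromatic number $k$~\cite{Lovasz78}. Its fractional chromatic number is $2+(k-2)/u$~\cite{ScheinermanUllman}. Finally, $\OR(G)\le\chi_f(G)$ for every graph $G$~\cite{Shannon}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps<1$. By taking complements, it suffices to find a graph with clique number $a$, chromatic number $k$, and OR-capacity differing from $r$ by less than $\eps$.

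Let $W$ be a Kneser graph with $\chi(W)=k$ and $\chi_f(W)<2+\eps$. Since $\chi_f(W)<3$, it is triangle-free. The graph $G:=K_a\sqcup W$ thus has $\omega(G)=a$, $\chi(G)=k$ and
\[
 \OR(G)\le\chi_f(G)=\max\{a,\chi_f(W)\}<a+\eps\le r+\eps.
\]
If $\OR(G)\ge r$, then $G$ itself is as required. Otherwise we apply Lemma~\ref{lem:ladder}(iii) with $g=5$ to the parameter $\OR$, which is capacity-like by Theorem~\ref{thm:examples}. This gives a triangle-free $k$-colorable graph $Z_i$ (possibly with no vertices) such that $r-\eps<\OR(G\sqcup Z_i)\le r$. The graph $G\sqcup Z_i$ still has clique number $a$ and chromatic number $k$.

The statement about the closure follows, since $1\in\cS\subseteq\{1\}\cup[2,\infty)$.
\end{proof}

\section{Increasing the odd-girth without losing capacity}\label{sec:ramsey}

In this section we prove Theorem~\ref{thm:lossless}. The mechanism is not ours. The use of separated palettes and of a hat guessing strategy to choose edge-colors is due to OpenAI~\cite{OpenAI}. The second coordinate, and the argument that it excludes the next odd cycle length, are due to Steiner~\cite[Lemma~3.3]{Steiner}. Our modification is to replace their stage-by-stage construction with a single code in $[N]^n$ whose density is only polynomially small in $n$. We give all details.

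\subsection{Auxiliary results}

The first lemma says that complete bipartite graphs have unbounded hat guessing number. It is due to Butler, Hajiaghayi, Kleinberg and Leighton~\cite{BHKL}. The papers~\cite{OpenAI,Steiner} need a version in which $s$ is polynomial in $N$. For us the size of $s$ is irrelevant, so we can include the short original argument.

\begin{lem}\label{lem:hats}
For every $N\ge2$ there are an integer $s\ge1$ and maps $\varphi,\psi:[N]^s\to[N]^s$ with the following property. For all $u,w\in[N]^s$, some $d\in[s]$ satisfies $u_d=\varphi(w)_d$ or $w_d=\psi(u)_d$.
\end{lem}

\begin{proof}
Let $\pi_1,\ldots,\pi_s$ be all the maps from $[N]^N$ to $[N]$; note that $s\ge N$. For $w\in[N]^s$, write $w':=(w_1,\ldots,w_N)$ and set $\varphi(w)_d:=\pi_d(w')$. For $u\in[N]^s$, let
\[
 B(u):=\{z\in[N]^N:\pi_d(z)\ne u_d\text{ for all }d\in[s]\}.
\]
If $|B(u)|\ge N$, then some $\pi_d$ maps $B(u)$ onto $[N]$ and thus takes the value $u_d$ on it, a contradiction. So we can list $B(u)$ as $z^1,\ldots,z^\ell$ with $\ell<N$. Let $\psi(u)_d$ be the $d$-th entry of $z^d$ for $d\le\ell$, and let $\psi(u)_d:=1$ for $d>\ell$.

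If $u_d\ne\varphi(w)_d$ for all $d$, then $w'\in B(u)$. Hence $w'=z^d$ for some $d\le\ell$, and $w_d=\psi(u)_d$.
\end{proof}

For $x\in[N]^n$ and $j\in[N]$, the \emph{$j$-th palette} of $x$ is the set
\[
 P_j(x):=\{c\in[n]:x_c=j\}.
\]

\begin{lem}\label{lem:code}
For all positive integers $N,s,n$ there is a set $X\subseteq[N]^n$ with $|X|\ge N^n/(n+1)^{2sN}$ such that the following holds for all $x,y\in X$ and $j\in[N]$. If $P_j(x)\ne P_j(y)$, then both $P_j(x)\setminus P_j(y)$ and $P_j(y)\setminus P_j(x)$ have at least $s$ elements.
\end{lem}

\begin{proof}
Call $P,Q\subseteq[n]$ \emph{close} if $|P|=|Q|$ and $|P\setminus Q|<s$. There are at most $(n+1)^{s-1}$ subsets of $[n]$ with fewer than $s$ elements. Hence each set is close to at most $(n+1)^{2s-2}$ sets, including itself. We can therefore greedily color the subsets of $[n]$ with $(n+1)^{2s-2}$ colors so that distinct close sets receive distinct colors.

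Let the \emph{type} of a subset consist of its size and its color. There are at most $(n+1)^{2s}$ types, and distinct sets $P,Q$ of the same type satisfy $|P\setminus Q|=|Q\setminus P|\ge s$. Classify the vectors $x\in[N]^n$ by the types of $P_1(x),\ldots,P_N(x)$, and let $X$ be a largest class.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lossless}}

The next lemma turns a coloring of $K_N$ with $q$ colors into a coloring of a complete graph on $N^{n-o(n)}$ vertices with $nq$ colors, and raises the odd-girth by $2$. We write $K_X$ for the complete graph on a set $X$, and regard color classes as spanning subgraphs.

\begin{lem}\label{lem:lift}
Let $N\ge2$, let $s$ be as in Lemma~\ref{lem:hats}, and let $g\ge3$ be odd. Let $\tau:E(K_{[N]})\to[q]$ be a coloring whose classes have odd-girth at least $g$. Then for every $n\ge1$ there are a set $X\subseteq[N]^n$ with $|X|\ge N^n/(n+1)^{2sN}$ and a coloring $\kappa:E(K_X)\to[n]\times[q]$ such that
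\begin{enumerate}[label=\textup{(\alph*)}]
 \item if $\kappa(xy)=(c,b)$, then $x_c\ne y_c$ and $\tau(x_cy_c)=b$;
 \item every color class of $\kappa$ has odd-girth at least $g+2$.
\end{enumerate}
\end{lem}

Informally, each edge chooses a coordinate in which its ends differ, and inherits the color of $\tau$ there. A monochromatic odd cycle of length $g$ then projects to a cycle of length $g$ under $\tau$, so its vertices have pairwise distinct entries in the chosen coordinate. We use hat guessing to choose the coordinates so that, on any such cycle, the two neighbors of the vertex with the largest entry are forced to have equal entries.

\begin{proof}
Let $\varphi,\psi$ be given by Lemma~\ref{lem:hats} and $X$ by Lemma~\ref{lem:code}. Fix a linear order $\prec$ on the subsets of $[n]$.

\paragraph*{Construction.} Let $x,y\in X$ be distinct. The \emph{level} of the edge $xy$ is the largest $j$ such that $P_j(x)\ne P_j(y)$. For this $j$, name the two ends so that $P:=P_j(x)\prec Q:=P_j(y)$. Let $a_1<\cdots<a_s$ be the $s$ smallest elements of $Q\setminus P$, let $a'_1<\cdots<a'_s$ be the $s$ smallest elements of $P\setminus Q$, and put
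\[
 u:=(x_{a_1},\ldots,x_{a_s}),\qquad w:=(y_{a'_1},\ldots,y_{a'_s}).
\]
If $u_d=\varphi(w)_d$ for some $d$, then take the least such $d$ and set $c:=a_d$. Otherwise Lemma~\ref{lem:hats} provides a least $d$ with $w_d=\psi(u)_d$, and we set $c:=a'_d$. We call $c$ the \emph{coordinate} of the edge $xy$. It lies in exactly one of $P$ and $Q$, so exactly one of $x_c$ and $y_c$ equals $j$. In particular $x_c\ne y_c$, and we may define
\[
 \kappa(xy):=\bigl(c,\tau(x_cy_c)\bigr).
\]
Thus (a) holds.

\paragraph*{Two properties.} We claim the following.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item An edge $xy$ with coordinate $c$ has level $\max\{x_c,y_c\}$. Consequently, $P_i(x)=P_i(y)$ for all $i>\max\{x_c,y_c\}$.
 \item Let $vx$ and $vx'$ be edges with coordinate $c$, and let $j:=v_c$. If $x_c,x'_c<j$ and $P_j(x)=P_j(x')$, then $x_c=x'_c$.
\end{enumerate}
For (i), let $j$ be the level of $xy$. We have seen that exactly one of $x_c,y_c$ equals $j$. If the other had a value $i>j$, then $c$ would lie in exactly one of $P_i(x)$ and $P_i(y)$, contrary to the maximality of $j$.

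For (ii), note that both edges have level $j$ by (i). Let $R:=P_j(v)$ and $T:=P_j(x)=P_j(x')$, so that $c\in R\setminus T$. Let $d$ be such that $c$ is the $d$-th smallest element of $R\setminus T$. Let $v^*\in[N]^s$ list the entries of $v$ at the $s$ smallest elements of $T\setminus R$, in order. If $T\prec R$, then in the construction for the edge $vx$ we have $(P,Q)=(T,R)$, $c=a_d$ and $w=v^*$, and therefore $x_c=\varphi(v^*)_d$. If $R\prec T$, then we have $(P,Q)=(R,T)$, $c=a'_d$ and $u=v^*$, and therefore $x_c=\psi(v^*)_d$. In both cases $x_c$ is determined by $v$, $T$ and $c$. The same formula gives $x'_c$, which proves (ii).

\paragraph*{Excluding short odd cycles.} Suppose that $v^1v^2\cdots v^\ell v^1$ is a cycle of odd length $\ell\le g$ whose edges all have color $(c,b)$. Let $z_i$ be the $c$-th entry of $v^i$. By (a), $z_1z_2\cdots z_\ell z_1$ is a closed walk in color class $b$ of $\tau$. If two of the $z_i$ were equal, then this walk would split into two shorter closed walks. One of them would have odd length less than $g$, contrary to our assumption on $\tau$. So $z_1,\ldots,z_\ell$ are pairwise distinct.

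We may assume that $j:=z_1$ is the largest of them. Applying (i) to the edges of the path $v^2v^3\cdots v^\ell$ gives $P_j(v^2)=P_j(v^3)=\cdots=P_j(v^\ell)$. Applying (ii) to the edges $v^1v^2$ and $v^1v^\ell$ now gives $z_2=z_\ell$. As $\ell\ge3$, this is a contradiction, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lossless}]
Every graph has odd-girth at least $3$, and homomorphisms compose. By induction on $g$, it therefore suffices to prove the following: if $F$ has odd-girth at least $g$ and $\eps>0$, then there is a graph $Z\to F$ of odd-girth at least $g+2$ with $\OR(Z)>\OR(F)-\eps$. If $F$ has no edges, we take $Z=F$. So assume that $F$ has an edge.

Choose $q$ such that $N:=\omega(F^q)\ge2$ satisfies $N^{1/q}>\OR(F)-\eps$. Let $p_1,\ldots,p_N\in V(F)^q$ form a clique in $F^q$, and write $p_i(b)$ for the $b$-th entry of $p_i$. For each edge $ij$ of $K_{[N]}$, let $\tau(ij)$ be some $b\in[q]$ with $p_i(b)p_j(b)\in E(F)$. The map $i\mapsto p_i(b)$ is a homomorphism from color class $b$ of $\tau$ to $F$. Hence all classes of $\tau$ have odd-girth at least $g$.

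For a given $n$, take $X$ and $\kappa$ from Lemma~\ref{lem:lift}. Let $Z$ be the disjoint union of the $nq$ color classes of $\kappa$, and denote by $x^{c,b}$ the copy of $x\in X$ in class $(c,b)$. By Lemma~\ref{lem:lift}(b), $Z$ has odd-girth at least $g+2$. By Lemma~\ref{lem:lift}(a), the map $x^{c,b}\mapsto p_{x_c}(b)$ is a homomorphism from $Z$ to $F$.

Finally, the vectors $(x^{c,b})_{(c,b)\in[n]\times[q]}$ with $x\in X$ form a clique in $Z^{nq}$, because the vectors belonging to $x\ne y$ have adjacent entries in position $\kappa(xy)$. Hence
\[
 \OR(Z)\ge|X|^{1/(nq)}\ge N^{1/q}\,(n+1)^{-2sN/(nq)}.
\]
Since $N$, $q$ and $s$ do not depend on $n$, the right-hand side exceeds $\OR(F)-\eps$ for large $n$.
\end{proof}

\section{Capacity-like graph parameters}\label{sec:examples}

It remains to prove Theorem~\ref{thm:examples}. We treat the Shannon capacity directly, so that Theorem~\ref{thm:main} does not depend on any duality theorem.

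\subsection{Shannon capacity}

\begin{lem}
The parameter $\OR$ is capacity-like.
\end{lem}

\begin{proof}
We have $(K_k)^n=K_{k^n}$, which gives (C1). A homomorphism $G\to H$ acts coordinatewise as a homomorphism $G^n\to H^n$, which gives (C2). Condition (C3) holds because $\OR$ is a limit. For (C4), note that $(K_k\vee G)^n$ is isomorphic to $K_{k^n}\vee G^n$. The vertex-set of this graph splits into $k^n$ induced copies of $G^n$, so its clique number is at most $k^n\omega(G^n)$.
\end{proof}

\subsection{The asymptotic spectrum and quantum capacities}

The \emph{asymptotic spectrum of graphs} $\cX$~\cite{Zuiddam} consists of all nonnegative graph parameters $F$ that are additive under disjoint union, are multiplicative under the strong product, satisfy $F(\overline{K_k})=k$ for all $k$, and satisfy $F(G)\le F(H)$ whenever $\overline G\to\overline H$.

\begin{lem}\label{lem:inf}
For every nonempty $\mathcal{Y}\subseteq\cX$, the parameter $f(G):=\inf_{F\in\mathcal{Y}}F(\overline G)$ is capacity-like.
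\end{lem}

\begin{proof}
The complement of $G\vee H$ is $\overline G\boxtimes\overline H$. Hence, for each $F\in\cX$, the parameter $G\mapsto F(\overline G)$ satisfies (C1) and (C2) and is multiplicative under $\vee$. It therefore satisfies (C3) and (C4) as well. Each of the four conditions is preserved under taking infima of nonnegative parameters.
\end{proof}

Taking for $\mathcal{Y}$ a single point gives the second item of Theorem~\ref{thm:examples}. Li and Zuiddam~\cite{LiZuiddam} proved that the entanglement-assisted Shannon capacity is the pointwise minimum of those $F\in\cX$ that are monotone under entanglement-assisted homomorphisms of the complements. They proved the same for the quantum Shannon capacity and quantum homomorphisms. So Lemma~\ref{lem:inf} also gives the third item, and the proof of Theorem~\ref{thm:examples} is complete.

\section{Concluding remarks}\label{sec:conc}

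Our proof locates a capacity near $r$ only by an intermediate value argument. It does not say which graph in the sequence of Lemma~\ref{lem:ladder} is the right one, and the graphs involved are enormous. In particular, it does not decide whether any specific non-integer belongs to $\cS$, nor whether $p/q\mapsto\Theta(E_{p/q})$ is continuous.

At the two ends of the sequence from $K_2$ to $K_k$, all capacity-like parameters nearly agree. In between, they may grow at different speeds. By a theorem of Shannon~\cite{Shannon}, $\chi_f$ governs zero-error communication with feedback, which makes the following case especially natural.

\begin{que}
Given a real $r\ge2$ and $\eps>0$, is there a graph $G$ with $r-\eps<\OR(G)\le\chi_f(G)<r+\eps$?
\end{que}

Our argument also gives no control over short even cycles. We do not know whether odd-girth can be replaced by girth in Theorem~\ref{thm:lossless}, and we cannot even answer the following.

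\begin{que}
Is $\OR$ unbounded on graphs of girth at least $5$?
\end{que}

\appendix

\section{Proof of Corollary~\ref{cor:infinite}}\label{app}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Let $k:=\lceil r\rceil$ and $H_0:=K_2$. We construct finite triangle-free $k$-colorable graphs $H_0\subseteq H_1\subseteq\cdots$, each a union of components of the next, with $\OR(H_j)\le r$. Given $H_{j-1}$, apply Lemma~\ref{lem:ladder}(iii) with $G=H_{j-1}$, $g=5$, $\eps=1/j$ and $f=\OR$. This gives a suitable graph $H_j$ with $r-1/j<\OR(H_j)\le r$.

Let $H$ be the union of all the $H_j$. It is countable and has clique number $2$, and $\OR(H)\ge\sup_j\OR(H_j)=r$. Conversely, every finite clique of $H^n$ is contained in $(H_j)^n$ for some $j$, and so has at most $r^n$ vertices. Hence $\OR(H)=r$, and $\overline H$ is the required graph.
\end{proof}

\end{document}
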